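# Singular and maximal Radon transforms over local fields of any characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the operator $f\mapsto\int f(\gamma_t(x))K(t)\,dt$ and its maximal analogue over a non-Archimedean local field, where $\gamma$ is analytic, $\gamma_0(x)\equiv x$ and $K$ is a Calderón–Zygmund kernel. Under the Jacobian curvature condition of Christ, Nagel, Stein and Wainger, we prove $L^p$ bounds for $1<p<\infty$, and sparse bounds, with no restriction on the characteristic. As a corollary, we bound the maximal function along any polynomial map into a unipotent group. We also show that the Stein–Wainger theorem for analytic curves is false in every positive characteristic.

## 1. Introduction

Our aim is to extend the $L^p$ theory of singular and maximal Radon transforms to all non-Archimedean local fields, including those of small characteristic. The operators in question are
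$$
f\mapsto\int f(\gamma_t(x))K(t)\,dt,\qquad f\mapsto\sup_{\delta}\frac1{|\{|t|\le\delta\}|}\int_{|t|\le\delta}|f(\gamma_t(x))|\,dt .
$$

Over $\mathbb R$, Christ, Nagel, Stein and Wainger [CNSW] proved that both are bounded on $L^p$, $1<p<\infty$, under a curvature condition. That condition has several equivalent forms: Hörmander's condition for certain vector fields, a Jacobian condition $(\mathcal C_J)$, and the absence of invariant submanifolds. For real analytic $\gamma$ no curvature is needed. This is due to Stein and Wainger [SW] for translates of a curve, and to Stein and Street [SS] in general. Nilpotent groups were treated by Ricci and Stein [RiS]. Sparse bounds were obtained by Lacey [La] for spherical means and by Hu [Hu] for the singular operators of [CNSW].

Much less is known over other local fields. Rogers [Ro] bounded maximal functions along polynomial curves over the $p$-adic numbers. Cluckers [Cl] proved Fourier decay for manifolds of finite type in characteristic zero or large characteristic. In small characteristic, Glazer and Hendel [GH] proved sublevel set estimates, which concern a single scale. Lê and Lott [LL] recently proved a discrete $L^2$ theorem for commuting polynomial actions, using the Frobenius map to reduce to monomials of degree prime to the characteristic. That reduction needs commutativity. We know of no earlier theorem for general $\gamma$ over a non-Archimedean field.

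Two examples show what changes in characteristic $\ell>0$. The first is
$$
\gamma_t(x)=\big(x_1+t_1,\ x_2+t_2(x_1+t_1)^\ell\big).
$$
Its vector fields $\partial_1$ and $x_1^\ell\partial_2$ commute and span only a line at the origin, although $t\mapsto\gamma_t(0)$ has nonzero Jacobian. Thus Lie brackets, on which the real proofs rest, no longer describe the geometry. The second is the analytic curve in Theorem 1.6, which has no invariant submanifold and yet fails to differentiate bounded functions. So the forms of the curvature condition are no longer equivalent. We prove that $(\mathcal C_J)$ is still sufficient.

Section 2 fixes the setting and proves an estimate at one scale. In Section 3 we construct a group that replaces the free nilpotent Lie group, and in Section 4 we lift $\gamma$ to it. Section 5 contains the proof of the main result and Section 6 the counterexample. A lemma on transported measures is proved in the appendix.

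### 1.1. Statement of the main result

Let $F$ be a non-Archimedean local field of characteristic $\ell\ge0$, with ring of integers $O$, uniformizer $\varpi$ and residue field of size $q$. We take $|\varpi|=q^{-1}$, use the maximum norm on $F^n$, and give $O^n$ Haar measure one. Put $B_j=\varpi^jO^k$.

Let $\gamma(x,t)=\gamma_t(x)\in F^n$ be given by convergent power series near $(0,0)\in F^n\times F^k$, with $\gamma_0(x)\equiv x$. For $\tau=(t_1,\dots,t_N)\in (F^k)^N$, write
$$
\Gamma^N(x,\tau)=\gamma_{t_N}\circ\dots\circ\gamma_{t_1}(x).
$$

**Definition 1.1.** The map $\gamma$ satisfies $(\mathcal C_J)$ if, for some $N$, some $n\times n$ minor of $\partial_\tau\Gamma^N(0,\tau)$ is a nonzero power series.

The kernel $K:F^k\setminus\{0\}\to\mathbb C$ is assumed to satisfy, for some $\theta>0$:

(a) $|K(t)|\lesssim|t|^{-k}$;

(b) $|K(t)-K(t')|\lesssim|t-t'|^\theta|t|^{-k-\theta}$ when $|t-t'|<|t|$;

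(c) $\sup_{i<j}\big|\int_{B_i\setminus B_j}K\big|<\infty$.

Given an initial scale $j_0$, define
$$
A_jf(x)=\frac1{|B_j|}\int_{B_j}f(\gamma_t(x))\,dt,\qquad \mathcal Mf=\sup_{j\ge j_0}A_j|f|,
$$
$$
T^{(I)}f(x)=\int_{B_{j_0}\setminus B_I}f(\gamma_t(x))K(t)\,dt,\qquad I>j_0 .
$$

**Theorem 1.2.** *Suppose $\gamma$ satisfies $(\mathcal C_J)$. There are a ball $X$ centered at $0$ and an integer $j_0$ such that each $\gamma_t$, $t\in B_{j_0}$, is an isometry of $X$ onto itself, and*
$$
\|\mathcal Mf\|_{L^p(X)}+\sup_I\|T^{(I)}f\|_{L^p(X)}\lesssim\|f\|_{L^p(X)},\qquad1<p<\infty .
$$

This follows from a sparse bound, whose statement needs a dyadic structure and a range of exponents. For $j\ge j_0$, let $\mathcal D_j$ consist of the closures of the orbits in $X$ of the group generated by $\{\gamma_t:t\in B_j\}$. We shall see that $\mathcal D_j$ is a finite partition of $X$ into open sets, which we call *cubes of generation $j$*. Write $\langle f\rangle_{Q,r}=(|Q|^{-1}\int_Q|f|^r)^{1/r}$. Let $\Sigma$ be the set of points $(1/r,1/s)$, $1<r\le s<\infty$, such that
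$$
\langle A_jf\rangle_{Q,s}\lesssim\langle f\rangle_{Q,r}\quad\text{uniformly in } f,\ j\ge j_0\text{ and }Q\in\mathcal D_j .
$$

**Definition 1.3.** A family $\mathcal S$ of cubes is *$\sigma$-sparse* if its members $S$ contain pairwise disjoint sets of measure at least $\sigma|S|$.

**Theorem 1.4.** *Suppose $\gamma$ satisfies $(\mathcal C_J)$.*

1. *For every $1<p<\infty$, the interior of $\Sigma$ contains a point $(1/r,1/s)$ with $r<p<s$.*
2. *Let $(1/r,1/s)$ be interior to $\Sigma$ and let $0<\sigma<1$. For all bounded $f,g$ on $X$ there is a $\sigma$-sparse family $\mathcal S$ such that*
$$
\int_X\mathcal Mf\,|g|+\sup_I\Big|\int_X(T^{(I)}f)\,g\Big|\lesssim\sum_{S\in\mathcal S}|S|\langle f\rangle_{S,r}\langle g\rangle_{S,s'} .
$$

For polynomial maps into unipotent groups, no curvature is required.

**Corollary 1.5.** *Let $H$ be a closed group of $h\times h$ upper unitriangular matrices over $F$. Let it act measurably on the right on a $\sigma$-finite measure space $\Omega$, preserving the measure. If $\mathbf p:F^k\to H$ is a polynomial map of degree at most $d$ with $\mathbf p(0)=1$, then*
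$$
\Big\|\sup_{j\in\mathbb Z}\frac1{|B_j|}\int_{B_j}|f(\omega\,\mathbf p(t))|\,dt\Big\|_{L^p(\Omega)}\le C\|f\|_{L^p(\Omega)},\qquad1<p<\infty,
$$
*where $C$ depends only on $F,k,d,h,p$.*

For analytic maps the situation is different.

**Theorem 1.6.** *Suppose $\ell>0$. There is an entire function $\phi$ on $F$, with $\phi(0)=0$ and $\phi(O)\subset O$, such that $\gamma_t(x)=x+(t,\phi(t))$ has the following properties.*

1. *No analytic submanifold of positive codimension through $0$ is locally invariant under $\gamma$.*
2. *There are open sets $E\subset O^2$ of arbitrarily small measure such that $\limsup_{j\to\infty}A_j1_E(x)=1$ for every $x\in O^2$. In particular, $\mathcal M$ is unbounded on $L^p(X)$ for every $p<\infty$, however small $X$ and $B_{j_0}$ are.*
3. *Let $K\ne0$ be real and locally constant on $F\setminus\{0\}$, with $K(\varpi t)=qK(t)$ and $\int_{|t|=1}K=0$. Then $\|T^{(I)}\|_{L^p(X)\to L^p(X)}\to\infty$ for every $p$.*

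The proof of Theorem 1.4 has two parts. The first is a modulus of continuity estimate, uniform in the scale. As in [RoS, CNSW], we lift to a free nilpotent object. Ours is built from the free associative algebra, and its coordinates are quasisymmetric functions. The main point is that it satisfies $(\mathcal C_J)$ in every characteristic. The second part combines this estimate with $L^p$ improving bounds and a Calderón–Zygmund decomposition of both functions, following the scheme of [La, Hu].

*Remark 1.7.* We do not decide whether curvature can be dropped for all polynomial $\gamma$ when $\ell>0$.

*Remark 1.8.* Implicit constants may depend on $F,\gamma,K,\sigma$ and the exponents, but not on scales or cubes. The number $\varepsilon>0$ may change from line to line. Unlabelled operator norms are Hilbert space norms. We write $O\langle x\rangle$ for the ring of power series whose coefficients lie in $O$ and tend to zero, and
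$$
\|\chi\|_\theta=\sup|\chi|+\sup_{t\ne t'}|\chi(t)-\chi(t')|\,|t-t'|^{-\theta}.
$$

## 2. The single scale operators

### 2.1. Setting revisited

*Step I: Normalization of $\gamma$.* Replace $\gamma$ by $\varpi^{-a}\gamma(\varpi^ax,\varpi^bt)$, taking first $a$ and then $b$ large. This preserves $(\mathcal C_J)$, and we may assume
$$
\gamma(x,t)=x+\varpi\eta(x,t),\qquad\eta\in O\langle x,t\rangle^n,\quad\eta(x,0)=0 .
$$
For $t\in O^k$, the map $\gamma_t$ is then an isometry of $O^n$ onto itself, so it preserves measure. Also
$$
|\gamma_t(x)-x|\le|t|.\tag{2.1}
$$
The inverse $\gamma_t^{-1}(x)$ belongs to $O\langle x,t\rangle^n$, being the fixed point of the contraction $u\mapsto x-\varpi\eta(u,t)$.

*Step II: Choice of $X$.* With $N$ as in Definition 1.1, put
$$
\Psi_x(\tau)=\gamma_{t_N}\circ\gamma_{s_N}^{-1}\circ\dots\circ\gamma_{t_1}\circ\gamma_{s_1}^{-1}(x),\qquad\tau=(s_1,t_1,\dots,s_N,t_N).
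$$
Setting every $s_i=0$ recovers $\Gamma^N$. Hence some $n\times n$ minor $J(x,\tau)$ of $\partial_\tau\Psi_x$ has $J(0,\cdot)\neq0$. Let $c$ be a coefficient of $J(0,\cdot)$ of largest absolute value. Choose $j_0\ge1$ with $q^{-j_0}<|c|$, and put $X=\varpi^{j_0}O^n$.

For $x\in X$, the series $J(x,\cdot)/c$ lies in $O\langle\tau\rangle$, and its reduction modulo $\varpi$ is nonzero and independent of $x$. By (2.1), $X$ is invariant under $\gamma_t$ for $t\in B_{j_0}$.

*Step III: The operators.* On $L^2(X)$, let $U_tf=f\circ\gamma_t$ and
$$
A_j^\chi=\int_{O^k}\chi(t)\,U_{\varpi^jt}\,dt,\qquad j\ge j_0 .
$$
For $m\ge j_0$, let $V_m$ be the space of functions constant on balls of radius $q^{-m}$, and let $\Pi_m$ be the orthogonal projection onto it. Let $E_j$ be the orthogonal projection onto the functions fixed by all $U_t$, $t\in B_j$. Isometries permute the balls of each radius. Hence $\Pi_m$ commutes with $U_t$, with $A_j^\chi$ and with $E_j$.

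### 2.2. A smoothing estimate

The next proposition is our only use of the curvature of $\gamma$. Its constant deteriorates as $j\to\infty$.

**Proposition 2.1.** *There is $\varepsilon_0>0$ such that, for $j,m\ge j_0$,*
$$
\|A_j^\chi(1-\Pi_m)\|\lesssim q^{kj-\varepsilon_0m}\|\chi\|_\theta .
$$

*Proof.* Let $A=A_j^\chi$ with $\|\chi\|_\theta=1$. Then
$$
(A^*A)^Nf(x)=\int f(\Psi_x(\varpi^j\tau))W(\tau)\,d\tau,\qquad W(\tau)=\prod_i\overline{\chi(s_i)}\chi(t_i).
$$
By Step II, Lemma A.1 applies to $\Psi_x$ uniformly in $x\in X$. A measure on $X$ that is invariant under translation by $\varpi^mO^n$ annihilates $(1-\Pi_m)f$. So, for locally constant $f$,
$$
\|(A^*A)^N(1-\Pi_m)f\|_\infty\lesssim q^{2Nkj-\varepsilon m}\|f\|_\infty .
$$
The operator on the left is self-adjoint and preserves each finite dimensional space $V_{m'}$. Its eigenvalues, and therefore its $L^2$ norm, obey the same bound. That norm equals $\|A(1-\Pi_m)\|^{2N}$. ∎

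**Corollary 2.2.** *There is an integer $m_0$ such that every cube in $\mathcal D_j$ is a union of balls of radius $q^{-m_0j}$. The $\mathcal D_j$ are nested finite partitions into sets of diameter at most $q^{-j}$, and $E_j$ is the conditional expectation with respect to $\mathcal D_j$.*

*Proof.* Choose $m_0$ so that $\|A_j(1-\Pi_{m_0j})\|<1$ for all $j\ge j_0$. If $E_jf=f$, then $(1-\Pi_{m_0j})f$ is fixed by $A_j$, and so it vanishes. Thus the range of $E_j$ lies in $V_{m_0j}$.

For every $m\ge m_0j$, this range therefore consists of the functions constant on the orbits of our group in the finite set $X/\varpi^mO^n$. The preimages of these orbits in $X$ do not depend on $m$, so they are the orbit closures. Nesting is clear, and (2.1) bounds the diameters. ∎

## 3. The group of quasisymmetric functions

### 3.1. Construction

Fix an integer $D\ge1$. A *word* is a nonempty sequence $w=(\alpha_1,\dots,\alpha_m)$ of nonzero multi-indices in $\mathbb N^k$. Its degree is $|w|=\sum|\alpha_i|$. For a commutative ring $C$, let $\mathcal A_C$ be the free associative $C$-algebra on letters $Y_\alpha$, modulo the monomials $Y_w=Y_{\alpha_1}\cdots Y_{\alpha_m}$ with $|w|>D$. We call the coefficient of $Y_w$ a *coordinate of degree $|w|$*. The elements with constant term $1$ form a group.

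Define
$$
P(t)=1+\sum_{0<|\alpha|\le D}t^\alpha Y_\alpha,\qquad\Phi_N(\tau)=P(t_1)\cdots P(t_N).
$$
The coordinates of $\Phi_N$ are the monomial quasisymmetric functions
$$
M_w(\tau)=\sum_{i_1<\dots<i_m}t_{i_1}^{\alpha_1}\cdots t_{i_m}^{\alpha_m}.
$$

Let $F_0$ be the prime field of $F$. Over its algebraic closure $\overline F_0$, the Zariski closures of the images of the $\Phi_N$ are irreducible, and they increase because $P(0)=1$. They therefore equal one variety $G$ for all large $N$. It is defined over $F_0$ and closed under multiplication. A closed submonoid of an algebraic group is a subgroup, so $G$ is an algebraic group. In particular, $G$ is smooth.

For large $N$, pullback by $\Phi_N$ identifies $\mathcal R=F_0[G]$ with the graded subalgebra of $F_0[\tau]$ generated by the $M_w$, $|w|\le D$. Let $\mathcal R_+$ be its ideal of positive degree. Choose coordinates $y_1,\dots,y_\nu$, of degrees $d_1\le\dots\le d_\nu\le D$, whose classes form a basis of $\mathcal R_+/\mathcal R_+^2$.

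By induction on the degree, the $y_i$ generate $\mathcal R$. Smoothness at $1$ gives $\nu=\dim G$, so they are algebraically independent. On $G$, each coordinate of degree $d$ is thus a weighted homogeneous polynomial of degree $d$ in the $y_i$. It follows that
$$
y=(y_1,\dots,y_\nu):G(F)\to F^\nu
$$
is a homeomorphism. (For $k=1$, Hazewinkel [Ha] proved that the quasisymmetric functions form a polynomial ring even over $\mathbb Z$. We do not need this.)

*Observation I. In the coordinates $y$, right translations preserve the Haar measure of $F^\nu$.* Indeed, for fixed $g'$, the difference $y_i(gg')-y_i(g)$ depends only on those $y_j(g)$ with $d_j<d_i$.

*Observation II. Let $u\in\mathcal R$ be homogeneous of degree $d$, where $1\le d\le D$. If all its partial derivatives in $\tau$ vanish, then $u\in\mathcal R_+^2$.*

To see this, note that $M_wM_{w'}$ is a sum of functions $M_{w''}$ of degree $|w|+|w'|$, obtained by grouping terms according to the relative order of their indices. So $u$ is a linear combination of the $M_w$ with $|w|=d$. If $\ell=0$, then $u=0$. If $\ell>0$, every exponent occurring in $u$ is divisible by $\ell$. Distinct $M_w$ share no monomial, so every word occurring in $u$ is an entrywise multiple $\ell w'$. Finally, $M_{\ell w'}=M_{w'}^\ell\in\mathcal R_+^2$.

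### 3.2. Curvature of the group

In positive characteristic, algebraically independent polynomials can have zero Jacobian. The next theorem shows that this does not happen here. Its proof adapts a classical argument on invariant differentials and the Cartier operator, used for commutative groups by Serre [Se].

**Theorem 3.1.** *For large $N$, some $\nu\times\nu$ minor of $\partial_\tau(y\circ\Phi_N)$ is a nonzero polynomial.*

*Proof.* Regard the $y_i$ as elements of $L=F_0(\tau)$. We must show that $dy_1,\dots,dy_\nu$ are linearly independent over $L$. Since $y_i$ is also a linear functional on $\mathcal A$, we can define the polynomial $1$-form
$$
\omega_i=y_i(\Phi_N^{-1}d\Phi_N)=dy_i+\sum_{d_j<d_i}a_{ij}\,dy_j .\tag{3.1}
$$
Here $a_{ij}$ is a weighted homogeneous polynomial of degree $d_i-d_j$ in the generators of degree less than $d_i$. In particular, $\omega_i$ is homogeneous of degree $d_i$. By triangularity, it suffices to show that the $\omega_i$ are independent.

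*Step I: For large $N$, the $L$-linear relations among the $\omega_i$ are spanned by relations with coefficients in $F_0$.*

For a tuple $\tau$ of any length over $\overline F_0$, let $\mathfrak v(\tau)$ be the range of the linear map $\Phi(\tau)^{-1}d\Phi(\tau)$. For a concatenation of two tuples, the product rule gives
$$
\mathfrak v(\tau,\tau')=\Phi(\tau')^{-1}\mathfrak v(\tau)\Phi(\tau')+\mathfrak v(\tau').
$$
Choose $\tau_0$ with $\dim\mathfrak v(\tau_0)$ maximal. Then $\mathfrak v(\tau,\tau_0)=\mathfrak v(\tau_0)$ for every $\tau$. Hence every $\mathfrak v(\tau)$ lies in the fixed space
$$
\mathfrak h=\Phi(\tau_0)\mathfrak v(\tau_0)\Phi(\tau_0)^{-1}.
$$
Comparing dimensions, we have equality for every tuple that ends in $\tau_0$.

So, for large $N$, the rank of $(\omega_i)$ over $L$ is $\dim y(\mathfrak h)$. The annihilator of $y(\mathfrak h)$ supplies $\nu-\dim y(\mathfrak h)$ independent relations with coefficients in $\overline F_0$. Since the forms are defined over $F_0$, there are equally many over $F_0$.

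*Step II: A relation of least degree.*

Suppose there is a nonzero relation. Relations with constant coefficients split into homogeneous ones. Take a nonzero relation $\sum_{d_i=d}c_i\omega_i=0$ with $c_i\in F_0$ and $d$ minimal. Let $y_1,\dots,y_e$ be the generators of degree less than $d$. By Step I and minimality, $\omega_1,\dots,\omega_e$ are independent over $L$. Hence so are $dy_1,\dots,dy_e$.

Put $u=\sum_{d_i=d}c_iy_i$, so that $u\notin\mathcal R_+^2$. By (3.1),
$$
du=\sum_{i\le e}a_i(y_1,\dots,y_e)\,dy_i,\tag{3.2}
$$
where $a_i$ is weighted homogeneous of degree $d-d_i$.

*Step III: The right side of (3.2) is the differential of a polynomial in $y_1,\dots,y_e$.*

Complete $dy_1,\dots,dy_e$ to a basis of the differentials of $L/F_0$ by adding differentials of some of the variables in $\tau$. Let $\partial_1,\partial_2,\dots$ be the dual derivations. The commutators $[\partial_i,\partial_j]$, and the powers $\partial_i^\ell$ if $\ell>0$, are derivations. They annihilate all the functions whose differentials form this basis, so they vanish. Since $a_i=\partial_iu$, we obtain the polynomial identities
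$$
\partial_ia_j=\partial_ja_i,\qquad\text{and}\qquad\partial_i^{\ell-1}a_i=0\ \text{ if }\ell>0.\tag{3.3}
$$

The gradient of any polynomial satisfies (3.3) as well. Suppose that, after subtracting gradients, we have arranged $a_1=\dots=a_{i-1}=0$. Then $\partial_1,\dots,\partial_{i-1}$ annihilate $a_i$. If $\ell>0$, the second identity says that no exponent of $y_i$ in $a_i$ is congruent to $-1$ modulo $\ell$. So in any characteristic $a_i$ has a termwise antiderivative in $y_i$, which is still annihilated by $\partial_1,\dots,\partial_{i-1}$. Subtracting its gradient gives $a_1=\dots=a_i=0$.

By induction, $du=d\psi$ for some weighted homogeneous $\psi\in F_0[y_1,\dots,y_e]$ of degree $d$. Each of $y_1,\dots,y_e$ has degree less than $d$, so $\psi\in\mathcal R_+^2$. Observation II gives $u-\psi\in\mathcal R_+^2$. Thus $u\in\mathcal R_+^2$, a contradiction. ∎

### 3.3. Smoothing on the group

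Let $\mathcal G\subset G(F)\cap\mathcal A_O$ be the compact group topologically generated by $P(B_0)$. Let $\mathcal G_1$ be the closed subgroup generated by $P(B_1)$. For $a\ge0$, define the open normal subgroup
$$
\mathcal G(a)=\mathcal G\cap(1+\varpi^a\mathcal A_O).
$$

**Proposition 3.2.** *The index $[\mathcal G:\mathcal G_1]$ is finite. Moreover, let $\pi$ be a continuous unitary representation of $\mathcal G$, let $Z_a$ be the orthogonal projection onto the vectors fixed by $\mathcal G(a)$, and put $\pi(\chi)=\int_{O^k}\chi(t)\pi(P(t))\,dt$. Then*
$$
\|\pi(\chi)(1-Z_a)\|\le Cq^{-\varepsilon a}\|\chi\|_\theta,
$$
*where $C$ and $\varepsilon>0$ depend only on $F,k,D,\theta$.*

*Proof.* Let $\Psi(\tau)=P(s_1)^{-1}P(t_1)\cdots P(s_N)^{-1}P(t_N)$. The map $y\circ\Psi$ is polynomial with coefficients in $O$. By Theorem 3.1 it has a nonzero $\nu\times\nu$ minor for large $N$, as one sees by setting $s_i=0$. We apply Lemma A.1 to it with $j=0$.

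Taking $W=1$ and $m$ large shows that $y(\mathcal G)$ has positive measure. The automorphism $Y_\alpha\mapsto\varpi^{|\alpha|}Y_\alpha$ of $\mathcal A_F$ maps $\mathcal G$ onto $\mathcal G_1$ and multiplies $y_i$ by $\varpi^{d_i}$. So $y(\mathcal G_1)$ has positive measure too. By Observation I, all right cosets of $\mathcal G_1$ have this same measure, and the index is finite.

Now let $\|\chi\|_\theta=1$ and $W=\prod_i\overline{\chi(s_i)}\chi(t_i)$. Then
$$
(\pi(\chi)^*\pi(\chi))^N=\int_{\mathcal G}\pi\,d\mu,\qquad\mu=\Psi_*(W\,d\tau).
$$
Lemma A.1 with $m=a$ writes $\mu=\mu_1+\mu_2$ on $\mathcal G$. Here $\|\mu_2\|\lesssim q^{-\varepsilon a}$, and $y_*\mu_1$ has a density that is constant on cosets of $\varpi^aO^\nu$.

If $g\in\mathcal G$ and $g'\in\mathcal G(a)$, then $y(gg')\equiv y(g)$ modulo $\varpi^a$. Together with Observation I, this shows that $\mu_1$ is right invariant under $\mathcal G(a)$. Hence $(\int\pi\,d\mu_1)(1-Z_a)=0$, and
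$$
\|(\pi(\chi)^*\pi(\chi))^N(1-Z_a)\|\lesssim q^{-\varepsilon a}.
$$
Since $\mathcal G(a)$ is normal, $Z_a$ commutes with $\pi$, and we may take the $2N$-th root. ∎

## 4. A uniform modulus of continuity

With $\varepsilon_0$ and $m_0$ from Section 2, we now fix $D$ so that
$$
D+1\ge\max(2m_0,\,2k/\varepsilon_0).\tag{4.1}
$$

### 4.1. The lifting

**Lemma 4.1.** *Let $j\ge j_0$ and $m=(D+1)j$. The finite group $\mathcal G/\mathcal G(m)$ acts on the right on $X/\varpi^mO^n$ in such a way that $P(t)$ acts as $\gamma_{\varpi^jt}$ for every $t\in O^k$.*

*Proof.* For $\varphi\in O\langle x\rangle$, expand
$$
\varphi(\gamma_t(x))=\varphi(x)+\sum_{\alpha\ne0}t^\alpha(\Theta_\alpha\varphi)(x).
$$
The $\Theta_\alpha$ are $O$-linear operators on $O\langle x\rangle$. Under the assignment $Y_\alpha\mapsto\varpi^{j|\alpha|}\Theta_\alpha$, words of degree greater than $D$ go to multiples of $\varpi^m$. We therefore get a homomorphism of $O$-algebras
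$$
\rho:\mathcal A_O/\varpi^m\mathcal A_O\to\operatorname{End}_O\big(O\langle x\rangle/\varpi^mO\langle x\rangle\big),\qquad\rho(P(t))\varphi=\varphi\circ\gamma_{\varpi^jt}.
$$
If $g=P(t_1)^{\pm1}\cdots P(t_i)^{\pm1}$, then $\rho(g)$ is composition with
$$
\gamma_{\varpi^jt_i}^{\pm1}\circ\dots\circ\gamma_{\varpi^jt_1}^{\pm1}.
$$
Apply $\rho(g)$ to the functions $x_1,\dots,x_n$. We find that this map, modulo $\varpi^m$, depends only on $g$ modulo $\varpi^m$. Such products $g$ are dense in $\mathcal G$, so they represent every class of $\mathcal G/\mathcal G(m)$. ∎

**Corollary 4.2.** *Let $\kappa=[\mathcal G:\mathcal G_1]^{-1}$. If $Q'\in\mathcal D_{j+1}$ is contained in $Q\in\mathcal D_j$, then $|Q'|\ge\kappa|Q|$.*

*Proof.* By (4.1), $m=(D+1)j\ge m_0(j+1)$. By Corollary 2.2, $Q$ and $Q'$ are then the preimages of orbits $x\mathcal G$ and $x\mathcal G_1$ in $X/\varpi^mO^n$. The first is covered by $[\mathcal G:\mathcal G_1]$ translates of the second. ∎

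### 4.2. The main lemma

**Lemma 4.3.** *Uniformly in $j\ge j_0$ and $a\ge0$,*
$$
\|A_j^\chi(1-E_{j+a})\|+\|(1-E_{j+a})A_j^\chi\|\lesssim q^{-\varepsilon a}\|\chi\|_\theta .
$$

*Proof.* Let $m=(D+1)j$. Both operators commute with $\Pi_m$, so we may treat $V_m$ and $V_m^\perp$ separately.

*Case I: The space $V_m$.* Lemma 4.1 gives a unitary representation $\pi$ of $\mathcal G$ on $V_m$ with $\pi(P(t))=U_{\varpi^jt}$. Thus $\pi(\chi)=A_j^\chi$ on $V_m$. Since $P(B_a)\subset\mathcal G(a)$, the range of $Z_a$ lies in the range of $E_{j+a}$. Hence
$$
1-E_{j+a}=(1-Z_a)(1-E_{j+a})=(1-E_{j+a})(1-Z_a).
$$
As $Z_a$ commutes with $\pi(\chi)$, both bounds follow from Proposition 3.2.

*Case II: The space $V_m^\perp$.* By (2.1), $V_{j+a}$ lies in the range of $E_{j+a}$. So both norms are at most $\|A_j^\chi(1-\Pi_{m'})\|$, where $m'=\max(m,j+a)$. By (4.1),
$$
kj-\varepsilon_0m'\le kj-\tfrac12\varepsilon_0m-\tfrac12\varepsilon_0a\le-\tfrac12\varepsilon_0a .
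$$
Proposition 2.1 now gives the result. ∎

## 5. Proof of the main result

### 5.1. Some reductions

Write $\Delta_i=E_i-E_{i-1}$. Put
$$
\chi_j(t)=q^{-kj}K(\varpi^jt)1_{|t|=1},\qquad c_j=\int\chi_j,\qquad C_i=\sum_{i\le j<I}c_j .
$$
By (a)–(c), $\|\chi_j\|_\theta+|C_j|\lesssim1$. Summation by parts gives
$$
T^{(I)}=C_{j_0}E_{j_0}+\sum_{j_0\le j<I}T_j,\qquad T_j=A_j^{\chi_j}-c_jE_j+C_{j+1}\Delta_{j+1}.\tag{5.1}
$$
For the maximal function we use instead $T_j=A_j-E_j$. In both cases the following hold, uniformly in $j$ and $I$:

(i) $T_j$ commutes with multiplication by $1_Q$ for $Q\in\mathcal D_j$;

(ii) $T_jE_j=E_jT_j=0$;

(iii) $|T_jf|\lesssim A_j|f|+E_j|f|$;

(iv) $\|T_j\Delta_{j+a}\|+\|\Delta_{j+a}T_j\|\lesssim q^{-\varepsilon a}$ for $a\ge1$.

The first two hold because each cube of generation $j$ is invariant under $\gamma_t$, $t\in B_j$. The third uses Corollary 4.2, and the fourth follows from Lemma 4.3.

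Call $(u,v)$ *admissible* if $1<u=v<\infty$, or if $(1/u,1/v)$ is interior to $\Sigma$. Give $Q\in\mathcal D_j$ its normalized measure. By (iii), $T_j$ is uniformly bounded on $L^1(Q)$, on $L^\infty(Q)$, and at each pair of exponents in $\Sigma$. An interior point of $\Sigma$ lies strictly between $(1/2,1/2)$ and another point of $\Sigma$. Riesz–Thorin interpolation with (iv) therefore gives, for admissible $(u,v)$ and $a,b\ge1$,
$$
\|T_j\Delta_{j+a}\|_{L^u(Q)\to L^v(Q)}\lesssim q^{-\varepsilon a},\qquad
\|\Delta_{j+b}T_j\Delta_{j+a}\|_{L^u(Q)\to L^v(Q)}\lesssim q^{-\varepsilon(a+b)}.\tag{5.2}
$$

The cubes shrink to points, so $1-E_j=\sum_{a\ge1}\Delta_{j+a}$ strongly on $L^2$. Using (ii) and $\Delta_i^2=\Delta_i$, we obtain, for bounded $f,g$,
$$
\Big|\int_Q(T_jf)g\Big|\lesssim\sum_{a\ge1}q^{-\varepsilon a}|Q|\langle\Delta_{j+a}f\rangle_{Q,u}\langle g\rangle_{Q,v'},\tag{5.3}
$$
$$
\Big|\int_Q(T_jf)g\Big|\lesssim\sum_{a,b\ge1}q^{-\varepsilon(a+b)}|Q|\langle\Delta_{j+a}f\rangle_{Q,u}\langle\Delta_{j+b}g\rangle_{Q,v'}.\tag{5.4}
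$$

### 5.2. The $L^p$ improving property

Take $T_j=A_j-E_j$. When $u=v=s$, the exponent $\varepsilon$ in (5.2) can be taken to be $\varepsilon_1\min(1/s,1/s')$, with $\varepsilon_1>0$ independent of $s$. By Corollary 4.2, $\Delta_{j+a}f$ is constant on subcubes of $Q$ of measure at least $\kappa^a|Q|$. Hence, for $r\le s$,
$$
\langle A_jf\rangle_{Q,s}\lesssim\Big(1+\sum_{a\ge1}q^{-a\varepsilon_1\min(1/s,1/s')}\kappa^{-a(1/r-1/s)}\Big)\langle f\rangle_{Q,r}.
$$
The series converges for all $r\le s$ sufficiently close to a given $p\in(1,\infty)$. This proves Theorem 1.4(1).

### 5.3. The sparse family

Fix $(1/r,1/s)$ interior to $\Sigma$, and bounded functions $f,g$. A set may occur in several generations, so we regard each cube $Q$ as labelled by its generation $j(Q)$.

Let $\lambda=2/(1-\sigma)$. For a cube $S$, let $\operatorname{ch}(S)$ consist of the first descendants $R$ of $S$ for which
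$$
\langle f\rangle_{R,r}>\lambda\langle f\rangle_{S,r}\quad\text{or}\quad\langle g\rangle_{R,s'}>\lambda\langle g\rangle_{S,s'} .
$$
These cubes are disjoint and have total measure at most $(1-\sigma)|S|$. Starting from $\mathcal D_{j_0}$ and iterating, we obtain a $\sigma$-sparse family $\mathcal S$. It depends on the two functions only through $|f|$ and $|g|$, and it does not depend on $I$.

For $S\in\mathcal S$, let $\mathcal T(S)$ consist of $S$ and its descendants, with the members of $\operatorname{ch}(S)$ and their descendants removed. These trees partition the collection of all cubes.

Fix $S$. By (i), its tree contributes nothing if $f$ or $g$ vanishes almost everywhere on $S$. We may therefore normalize $\langle f\rangle_{S,r}=\langle g\rangle_{S,s'}=1$. Both averages are then $O(1)$ on the cubes of $\mathcal T(S)$ and, by Corollary 4.2, on those of $\operatorname{ch}(S)$. Decompose
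$$
f1_S=f^0+f^1,\qquad f^1=\sum_{R\in\operatorname{ch}(S)}f_R,\qquad f_R=\Big(f-\frac1{|R|}\int_Rf\Big)1_R .
$$
By martingale convergence, $\|f^0\|_\infty\lesssim1$. Decompose $g1_S=g^0+g^1$ in the same way.

**Lemma 5.1.** *For $a\ge1$, with the sums taken over $Q\in\mathcal T(S)$,*
$$
\sum_Q|Q|\langle\Delta_{j(Q)+a}f^0\rangle_{Q,u}^u\lesssim|S|,\qquad2\le u<\infty,\tag{5.5}
$$
$$
\sum_Q|Q|\langle\Delta_{j(Q)+a}f^1\rangle_{Q,u}^u\lesssim a|S|,\qquad1\le u\le r.\tag{5.6}
$$
*Also $\langle\Delta_{j(Q)+a}f^1\rangle_{Q,r}\lesssim1$ for $Q\in\mathcal T(S)$. The same statements hold for $g$, with $s'$ in place of $r$.*

*Proof.* Since $f^0$ is bounded, the sum in (5.5) is at most a constant times
$$
\sum_j\|\Delta_{j+a}f^0\|_2^2\le\|f^0\|_2^2\lesssim|S|.
$$

Next let $Q\in\mathcal T(S)$ have generation $j$. Every $R\in\operatorname{ch}(S)$ that meets $Q$ has $j(R)>j$. Also $\Delta_{j+a}f_R=0$ when $j(R)\ge j+a$, because $f_R$ has mean zero. The $f_R$ have disjoint supports, so the sum in (5.6) is at most a constant times
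$$
\sum_j\ \sum_{R:\ j<j(R)<j+a}\|f_R\|_u^u\lesssim a\sum_R|R|\le a|S| .
$$
The last assertion follows from $\langle f^1\rangle_{Q,r}\le\langle f\rangle_{Q,r}+\|f^0\|_\infty$. ∎

### 5.4. Estimation of the singular integral

*Claim:*
$$
\sum_{Q\in\mathcal T(S)}\Big|\int_Q(T_{j(Q)}f)\,g\Big|\lesssim|S|,\tag{5.7}
$$
*where $T_j$ is given by (5.1) for $j<I$ and is zero otherwise.*

We apply (5.4) to four pairs of functions, with the following admissible exponents.

| Functions | Exponents |
|---|---|
| $f^0,g^0$ | $u=v=2$ |
| $f^0,g^1$ | $u=v=\max(2,s)$ |
| $f^1,g^0$ | $u=v=\min(2,r)$ |
| $f^1,g^1$ | $u=r,\ v=s$ |

Fix $a$ and $b$. In the first three cases, Hölder's inequality with exponents $u,u'$ and Lemma 5.1 bound the sum over $Q$ by $Cab|S|$.

In the fourth case, we have $r'\ge s'$ and the averages are bounded. Hence
$$
\sum_Q|Q|\langle\Delta_{j(Q)+b}g^1\rangle_{Q,s'}^{r'}\lesssim\sum_Q|Q|\langle\Delta_{j(Q)+b}g^1\rangle_{Q,s'}^{s'}\lesssim b|S| .
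$$
Hölder's inequality with exponents $r,r'$ again gives $Cab|S|$. Since $\sum_{a,b}ab\,q^{-\varepsilon(a+b)}<\infty$, the claim follows.

Undo the normalization and sum (5.7) over $S\in\mathcal S$. The remaining term $C_{j_0}E_{j_0}$ in (5.1) is controlled by the cubes of $\mathcal D_{j_0}\subset\mathcal S$. This proves the sparse bound for $T^{(I)}$.

### 5.5. Estimation of the maximal function

We may assume $f,g\ge0$. Partition $X$ according to the first index at which $\max_{j_0\le j<I}A_jf$ is attained. This writes $g=\sum_jg_j$, where the $g_j\ge0$ are carried by disjoint sets, and
$$
\int g\max_{j_0\le j<I}A_jf=\sum_{S\in\mathcal S}\ \sum_{Q\in\mathcal T(S)}\int_Q\big(E_{j(Q)}f+T_{j(Q)}f\big)g_{j(Q)},
$$
with $T_j=A_j-E_j$. Fix $S$ and normalize as before. By disjointness,
$$
\sum_{Q\in\mathcal T(S)}|Q|\langle g_{j(Q)}\rangle_{Q,u}^u\le\int_Sg^u\le|S|,\qquad1\le u\le s'.\tag{5.8}
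$$
Also $\langle g_{j(Q)}\rangle_{Q,s'}\lesssim1$.

Since $E_{j(Q)}f\lesssim1$ on $Q$, the terms containing $E_{j(Q)}$ contribute $O(|S|)$. For the other terms we use (5.3), with $u=v=\max(2,s)$ for $f^0$ and $(u,v)=(r,s)$ for $f^1$. The second and fourth cases of Section 5.4 apply, with (5.8) replacing the estimates for $g^1$, and give $O(|S|)$. Summing over $S$ and letting $I\to\infty$ completes the proof of Theorem 1.4. ∎

### 5.6. Consequences

*Proof of Theorem 1.2.* Choose $r<p<s$ by Theorem 1.4(1). By sparseness, the form in Theorem 1.4(2) is at most
$$
\sigma^{-1}\int_X\sup_j(E_j|f|^r)^{1/r}\,\sup_j(E_j|g|^{s'})^{1/s'} .
$$
Since $p>r$ and $p'>s'$, the inequalities of Hölder and Doob bound this by $C\|f\|_p\|g\|_{p'}$. Duality proves the theorem for bounded $f$. The general case follows by density and monotone convergence. ∎

*Proof of Corollary 1.5.* Take the group $G$ of Section 3 with $D=dh$, and identify $G(F)$ with $F^\nu$ by means of $y$. The polynomial map $\gamma_t(g)=gP(t)$ satisfies $(\mathcal C_J)$, by Theorem 3.1.

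For this map, the cube of generation $j_0$ containing $1$ is the compact group $\mathcal G'$ generated by $P(B_{j_0})$. It has positive measure, and by Observation I the restricted measure is a Haar measure. Theorem 1.2 shows that the associated operator $\mathcal M$ is bounded on $L^p(\mathcal G')$.

Write $\mathbf p(t)=1+\sum t^\alpha N_\alpha$, where the $N_\alpha$ are strictly upper triangular and vanish for $|\alpha|>d$. For $i\in\mathbb Z$, the assignment $Y_\alpha\mapsto\varpi^{i|\alpha|}N_\alpha$ annihilates all words of degree greater than $dh$. It therefore induces a continuous homomorphism $\rho:\mathcal G'\to H$ with $\rho(P(t))=\mathbf p(\varpi^it)$.

Apply the bound on $\mathcal G'$ to the function $g\mapsto f(\omega\rho(g))$, raise it to the power $p$, and integrate in $\omega$. Since the action preserves measure, we get the required inequality for the supremum over $j\ge j_0+i$, with a constant independent of $i$. Let $i\to-\infty$. ∎

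## 6. An analytic counterexample

In this section $F=\mathbb F_q((\varpi))$ has characteristic $\ell>0$. Write $x=\sum x[m]\varpi^m$ with $x[m]\in\mathbb F_q$. Each digit $x\mapsto x[m]$ is additive.

**Lemma 6.1.** *There is an entire function $\phi$, with $\phi(0)=0$ and $\phi(O)\subset O$, that has the following property. For every locally constant $\varphi:O\to\mathbb F_q$ with $\varphi(0)=0$, there are infinitely many $m\ge0$ such that*
$$
\phi(t)[m]=\varphi(t)\quad\text{for all }t\in O.
$$

*Proof.* There are countably many such functions $\varphi$. List them as $\varphi_1,\varphi_2,\dots$, each infinitely often. Since $\mathbb F_q$ is perfect, we can write $\varphi_i=\psi_i^{\ell^{i+1}}$ with $\psi_i:O\to\mathbb F_q$ locally constant.

Every continuous function $O\to F$ is a uniform limit of polynomials [Ka]. Choose $R_i\in F[t]$ with $|R_i-\psi_i|<1$ on $O$. Subtracting $R_i(0)$, we may assume $R_i(0)=0$. Choose $e_i\ge0$ so large that $\varpi^{e_i}R_i(\varpi^{-i}t)$ has coefficients in $O$, and put
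$$
\phi(t)=\sum_{i\ge1}\varpi^{\ell^i}\big(\varpi^{e_i}R_i(t)\big)^{\ell^{i+1}}.
$$
For $i\ge a\ge0$, the $i$-th term of $\phi(\varpi^{-a}t)$ is a polynomial with coefficients in $\varpi^{\ell^i}O$. Hence $\phi$ is entire and $\phi(O)\subset O$.

Let $t\in O$. The nonzero digits of the $i$-th term lie at positions congruent to $\ell^i$ modulo $\ell^{i+1}$. These sets of positions are disjoint for different $i$. At $m=\ell^i+e_i\ell^{i+1}$ we therefore have
$$
\phi(t)[m]=\big(R_i(t)[0]\big)^{\ell^{i+1}}=\varphi_i(t).\qquad∎
$$

*Proof of Theorem 1.6.* Take $\phi$ from Lemma 6.1.

(1) An invariant submanifold through $0$ contains the graph of $\phi$ near $0$. If it has positive codimension, it coincides with that graph locally. Invariance then forces $\phi$ to be additive on some $B_j$. By Lemma 6.1, every locally constant $\varphi:O\to\mathbb F_q$ with $\varphi(0)=0$ would then be additive on $B_j$, which is false.

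(2) Fix $N\ge1$. For $v\in\mathbb F_q^N$, choose integers $j(v)\ge N$ so that the annuli $B_{j(v)}\setminus B_{j(v)+N}$ are pairwise disjoint. Define $\varphi:O\to\mathbb F_q^N$ to equal $v$ on the annulus indexed by $v$, and $0$ off these annuli.

By Lemma 6.1, there is a map $\lambda_N:O\to\mathbb F_q^N$, consisting of $N$ distinct digits, with $\lambda_N(\phi(t))=\varphi(t)$. The open set
$$
\Omega_N=\{x\in O^2:\lambda_N(x_2)=0\}
$$
has measure $q^{-N}$. Given any $x\in O^2$, take $v=-\lambda_N(x_2)$. Then $\gamma_t(x)\in\Omega_N$ for every $t$ in the annulus indexed by $v$, so
$$
A_{j(v)}1_{\Omega_N}(x)\ge1-q^{-N}.
$$
The set $E=\bigcup_{N\ge N_0}\Omega_N$ has the required properties when $N_0$ is large. For any ball $X\subset O^2$, it follows that $\mathcal M1_{E\cap X}=1$ on $X$, which proves unboundedness.

(3) Let $\varphi$ be the $\mathbb F_q$-valued indicator of $\{t\in O\setminus B_I:K(t)>0\}$, and choose $m$ with $\phi(t)[m]=\varphi(t)$. Let $\zeta$ be an additive character of $\mathbb F_q$ with $\zeta(1)\ne1$, and put $f(x)=\zeta(x_2[m])$. The homogeneity and cancellation of $K$ give
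$$
T^{(I)}f=(\zeta(1)-1)(I-j_0)\Big(\int_{|t|=1}\max(K,0)\Big)f .
$$
Since $|f|=1$ and the integral is positive, the norms tend to infinity. ∎

## Appendix A. Transported measures

The following lemma is an ultrametric counterpart of [CNSW, Proposition 7.2]. Sublevel set estimates like the one in Step I are known; see [GH]. We include a proof because we need the stated uniformity.

**Lemma A.1.** *Let $\Psi\in O\langle\tau_1,\dots,\tau_e\rangle^n$, and let $J$ be an $n\times n$ minor of $\partial_\tau\Psi$. Suppose $J=cJ_1$, where $c\in O\setminus\{0\}$ and $J_1\in O\langle\tau\rangle$ has nonzero reduction $\overline J_1$ modulo $\varpi$. Let $j,m\ge0$ and $\|W\|_\theta\le1$.*

*Then the image of the measure $W\,d\tau$ on $O^e$ under $\tau\mapsto\Psi(\varpi^j\tau)$ is a sum $\mu_1+\mu_2$ of measures carried by the range of that map, where $\mu_1$ is invariant under translation by $\varpi^mO^n$ and*
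$$
\|\mu_2\|\le Cq^{ej-\varepsilon m}.
$$
*Here $\|\cdot\|$ denotes total variation, and $C,\varepsilon>0$ depend only on $F,e,\theta,|c|,\overline J_1$.*

*Proof.*

*Step I: Sublevel sets.* We claim that, for some $d\ge1$ depending only on $\overline J_1$,
$$
|\{\tau\in O^e:|J_1(\tau)|\le\delta\}|\le d\,\delta^{1/d},\qquad\delta>0.\tag{A.1}
$$
This is clear if $\overline J_1$ is constant. Otherwise, take an integer $h>\deg\overline J_1$ and make the measure preserving substitution $\tau_i\mapsto\tau_i+\tau_e^{h^i}$ for $i<e$. Distinct monomials of $\overline J_1$ acquire distinct degrees in $\tau_e$. The new reduction therefore has some degree $d\geq1$ in $\tau_e$, and its leading coefficient is a nonzero constant.

Fix the other variables. The Weierstrass preparation theorem [BGR, §5.2.2] says that a series in $O\langle\tau_e\rangle$ whose reduction has degree $d$ is a unit times a monic polynomial of degree $d$. The unit has absolute value one on $O$. So every point of the sublevel set is within $\delta^{1/d}$ of one of $d$ roots in $\overline F$. This gives (A.1).

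*Step II: Balls on which $J$ is large.* We may assume $m\ge\max(4,2j)$, since otherwise we can take $\mu_1=0$. Let $b=\lfloor m/4\rfloor$, and partition $O^e$ into balls of radius $q^{-b}$. Call a ball *good* if $|J(\varpi^j\tau)|>q^{-b}$ at one of its points. Since $J$ is $1$-Lipschitz, this then holds at all of its points. By (A.1), the other balls have total measure $O(q^{ej-b/d})$.

On the dilate by $\varpi^j$ of a good ball, freeze the $e-n$ variables that do not index columns of $J$. In the remaining variables, write
$$
\Psi(z+\xi)=\Psi(z)+\mathsf L\xi+R(\xi),\qquad\xi\in\varpi^{b+j}O^n,
$$
where $R$ has coefficients in $O$ and vanishes to second order. We have $\|\mathsf L^{-1}\|\le|\det\mathsf L|^{-1}<q^b$, and $R$ has Lipschitz constant at most $q^{-b-j}$ on this set. Hence $\xi\mapsto\xi+\mathsf L^{-1}R(\xi)$ is an isometry of $\varpi^{b+j}O^n$ onto itself.

It follows that uniform measure on the slice is carried to uniform measure on a coset of $\mathsf L\varpi^{b+j}O^n$. This subgroup contains $\varpi^{2b+j}O^n$, and hence $\varpi^mO^n$. Integrating in the frozen variables, we see that the image of Haar measure on a good ball is invariant under $\varpi^mO^n$.

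*Step III: The decomposition.* Replace $W$ by one of its values on each good ball, and by zero on the other balls. Let $\mu_1$ be the image of the resulting measure. It has the required invariance by Step II, and the remainder has total variation $O(q^{-\theta b}+q^{ej-b/d})$. ∎
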